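\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\B{\mathcal{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A Necessary and Sufficient Condition for\\ $L^p$ Stokes Resolvent Estimates in Unbounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Building on Shen's treatment of the pressure in bounded Lipschitz domains, we characterize the unbounded domains in which the no-slip Stokes operator generates a semigroup in solenoidal $L^p$. This happens if and only if the Helmholtz projection is bounded, in a large-scale $L^p$ norm, on fields supported near the boundary. The semigroup is then analytic of angle $\pi/2$. The result covers uniformly $C^2$ domains in $\R^d$ for $1<p<\infty$, and uniformly Lipschitz domains in $\R^3$ for $3/2\le p<\infty$.

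The appendices apply the criterion. In particular, we construct a uniformly smooth domain in which the Stokes semigroup does not exist in $L^p$ for any $p\neq2$, and another in which it is analytic for all $1<p<2$ although the Helmholtz decomposition fails for each of these $p$.
\end{abstract}

\section{Introduction}

Let $\Omega\ne\R^d$ be a possibly unbounded domain in $\R^d$, $d\ge2$. We study the problem
\begin{equation}\label{eq}
-\Delta u+\nabla\phi+\lambda u=F,\quad \dv u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
for $\lambda$ in the sector $\Sigma_\theta=\{z\ne0:|\arg z|<\pi-\theta\}$, $0<\theta<\pi/2$. Let $L^2_\sigma(\Omega)$ and $V$ be the closures in $L^2$ and $H^1$ of the space $C^\infty_{0,\sigma}(\Omega)$ of divergence-free test fields. Let $P$ be the orthogonal (Helmholtz) projection onto $L^2_\sigma(\Omega)$, and $Q=I-P$. The Stokes operator $A$ is the self-adjoint operator in $L^2_\sigma(\Omega)$ given by the Dirichlet integral on $V$. By the solution of \eqref{eq} we mean $u=(\lambda+A)^{-1}PF$.

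We call $\Omega$ uniformly Lipschitz if there are $r_0,M>0$ such that in each ball $B(x_0,r_0)$, $x_0\in\partial\Omega$, it coincides after a rigid motion with the region above the graph of an $M$-Lipschitz function. It is uniformly $C^m$ if these functions are $C^m$, with derivatives of orders $1,\dots,m$ bounded by $M$. We consider two cases:
\begin{itemize}
\item[(I)] $d=3$, $\Omega$ is uniformly Lipschitz, and $3/2\le p\le\infty$;
\item[(II)] $d\ge2$, $\Omega$ is uniformly $C^2$, and $1<p<\infty$.
\end{itemize}
Put $\delta(x)=\dist(x,\R^d\setminus\Omega)$ and $\Omega_\rho=\{x\in\Omega:\delta(x)<\rho\}$. Functions on $\Omega$ are extended by zero. If $I_k$ is the unit cube centered at $k\in\Z^d$, we write
$$
\|G\|_{p,q}=\big\|\big(\|G\|_{L^q(I_k)}\big)_{k}\big\|_{\ell^p(\Z^d)}.
$$

\begin{thm}\label{main}
Assume {\rm(I)} or {\rm(II)}, with $p<\infty$. The following are equivalent.
\begin{itemize}
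\item[\rm(a)] There is $C$ such that $\|e^{-\tau A}F\|_{L^p}\le Ce^{C\tau}\|F\|_{L^p}$ for all $F\in C^\infty_{0,\sigma}(\Omega)$ and $\tau>0$.
\item[\rm(b)] For each $\theta\in(0,\pi/2)$ there are $C,\lambda_0$ such that the solution of \eqref{eq} satisfies
\begin{equation}\label{res}
|\lambda|\,\|u\|_{L^p(\Omega)}\le C\|F\|_{L^p(\Omega)}
\end{equation}
for all $F\in L^2_\sigma(\Omega)\cap L^p$ and all $\lambda\in\Sigma_\theta$ with $|\lambda|\ge\lambda_0$.
\item[\rm(c)] For some $\rho>0$, or equivalently for every $\rho>0$, there is $C$ such that
\begin{equation}\label{cond}
\|PG\|_{p,2}\le C\|G\|_{p,2}\quad\text{for all }G\in L^2(\Omega;\C^d)\text{ vanishing outside }\Omega_\rho .
\end{equation}
\end{itemize}
In case {\rm(II)}, and in case {\rm(I)} with $p\le3$, both norms in \eqref{cond} may be replaced by that of $L^p(\Omega)$. In case {\rm(I)}, {\rm(c)} implies {\rm(b)} also for $p=\infty$.
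\end{thm}

Statement (a) holds whenever $e^{-\tau A}$ extends to a $C_0$-semigroup on some closed subspace of $L^p$ containing $C^\infty_{0,\sigma}(\Omega)$. Statement (b) gives an analytic semigroup of angle $\pi/2$ on the closure of $L^2_\sigma(\Omega)\cap L^p$ in $L^p$.

\begin{cor}\label{cor}
Let $\Omega$ be uniformly $C^2$ with $\sup\delta<\infty$, and let $1<p<\infty$. Then {\rm(a)} and {\rm(b)} hold if and only if $P$ is bounded on $L^p(\Omega;\C^d)$.
\end{cor}

\begin{thm}\label{examples}
Let $d\ge2$.
\begin{enumerate}
\item There is a uniformly $C^3$ domain in $\R^d$ for which {\rm(a)} and {\rm(b)} fail for every $p\in(1,\infty)$, $p\ne2$.
\item There is a uniformly $C^3$ domain in $\R^d$ for which {\rm(b)} holds for every $1<p\le2$, while $P$ is unbounded on $L^p$ for every $p\ne2$.
\item The region above any Lipschitz graph in $\R^d$ satisfies {\rm(c)} for $2\le p\le\infty$.
\end{enumerate}
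\end{thm}

Estimate \eqref{res} is classical for $1<p<\infty$ in smooth bounded and exterior domains, perturbed half-spaces, layers and aperture domains; see \cite{FS} and the survey \cite{HS}. In a general unbounded domain the Helmholtz decomposition of $L^p$ may fail, even if the boundary is smooth \cite{Bog}. For this reason Farwig, Kozono and Sohr \cite{FKS} replaced $L^p$ by $L^p\cap L^2$ or $L^p+L^2$. In $L^p$ itself, Geissert, Heck, Hieber and Sawada \cite{GHHS} proved that the Helmholtz decomposition is sufficient for analyticity in uniformly $C^3$ domains. Bolkart, Giga, Miura, Suzuki and Tsutsui \cite{BGMST} showed, using planar sector-like domains, that it is not necessary when $p>2$. For $p=\infty$ there are sufficient conditions in terms of the Neumann problem \cite{AG,AGH}, and a counterexample in layers \cite{vB}.

These works leave open the problem of finding the exact condition. To our knowledge it was not even known whether \eqref{res} holds for $2<p<\infty$ in every uniformly smooth domain, nor whether it can hold for $p<2$ without the Helmholtz decomposition. Theorems \ref{main} and \ref{examples} answer these questions. It is essential that the forces are solenoidal: if \eqref{res} is required for all $F$, letting $\lambda\to\infty$ shows that $P$ is bounded, as in \cite[Appendix B]{Shen}. We do not prove that (c) is necessary for $p=\infty$, and we do not consider small $\lambda$.

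Our approach comes from Shen's proof \cite{Shen} of \eqref{res} in bounded Lipschitz domains in $\R^3$, which refines \cite{AGH,GS}. There, the pressure and the divergence correction created by a cut-off are reduced to boundary terms. These are controlled by a trace theorem and nontangential-maximal-function estimates, and the argument closes because the stationary $W^{1,q}$ theory reaches some $q>3$. We use this idea in the following form. Let $t=|\lambda|^{-1/2}$, let $\omega$ be the vorticity, and let $\eta_t$ cut off the layer $\Omega_t$. Then
\begin{equation}\label{intro-id}
Au=-\dv(\eta_t\omega)+PG,
\end{equation}
where $G$ lives in $\Omega_{2t}$ and is controlled locally by $|F|+|\lambda||u|$. Thus the shape of $\Omega$ at infinity enters only through $PG$. By the trace and maximal-function estimates, the long-range part of $PG$ carries a factor $t^{1-1/p}$ when $p\ge2$. For $d=3$ and large $p$ this beats the Sobolev loss $t^{3/p-3/q}$, and gives (c)$\Rightarrow$(b).

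For the converse we approximate $Pg$ by $v=(I+t^2A)^{-1}Pg$. Solenoidal test fields detect only the vorticity of $v$. However, the no-slip condition allows us to apply the Biot--Savart law in $\R^d$, and (a) then bounds $v$ near $\partial\Omega$ with a loss $t^{-\gamma}$, $\gamma<1$. The boundary estimate, used twice, gains $t^{1/2}\cdot t^{1/2}$ in \eqref{intro-id}. This allows us to recover $Pg$ by iteration.

Some further notation will be needed. The cube $NI_k$ is concentric with $I_k$ and has side $N$. The operators associated with another domain $D$ are $P_D,Q_D,A_D$. The vorticity of $u$ is the matrix $\omega_{ij}=\partial_ju_i-\partial_iu_j$, so that $\dv\omega=\Delta u$ when $\dv u=0$. The smooth function $\eta_t$ takes values in $[0,1]$, equals $0$ where $\delta\le t$ and $1$ where $\delta\ge2t$, and satisfies $|\nabla\eta_t|\le C/t$. We fix a radial mollifier $\varphi\ge0$ supported in $B(0,1/2)$, and put $\varrho=\varphi*\varphi$ and $\varrho_t=t^{-d}\varrho(\cdot/t)$.

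To ensure that the quantities we absorb are finite, we use the sequence spaces $Y=Y(m,\kappa)$, $\kappa\ge1$, with norm
$$
\|a\|_Y=\inf\{\|a'\|_{\ell^m}+\kappa\|a''\|_{\ell^2}:a=a'+a''\}.
$$
This norm is monotone, translation invariant and finite on $\ell^2$, and it increases to $\|a\|_{\ell^m}$ as $\kappa\to\infty$. We define $\|G\|_{Y,q}$ with $Y$ in place of $\ell^p$. A bound for a linear operator that holds with both outer norms $\ell^m$ and $\ell^2$ also holds with outer norm $Y$: on each $I_k$, split the field into two scalar multiples of itself. No constant below depends on $\kappa$, $k$ or $t$.

\section{Local estimates}

A dilation of $\Omega$ does not affect (a), (b) or (c), except for the value of $\rho$. We may therefore assume that $r_0$ is large and, in case (II), that $\partial\Omega$ is nearly flat at unit scale. There is then $R=R(d,M)\ge5$ such that, for each $I_k$ meeting $\Omega$, we can choose a domain $D_k$ with
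$$
\Omega\cap5I_k\subset D_k\subset\Omega\cap RI_k .
$$
We take $D_k$ to be a ball or a cylinder over the graph, with rounded corners in case (II). It is star-shaped with respect to a unit ball, and its Lipschitz character ($C^2$ character in case (II)) is bounded uniformly in $k$. Let $\chi_k\in C_0^\infty(4I_k)$ be translates of one function, with $\chi_k=1$ on $3I_k$. We often write $D=D_k$ and $\chi=\chi_k$.

Let $\B$ be the Bogovski\u{\i} operator of $D$. If $\xi$ is supported in $\overline D$ and has integral zero, then $\B\xi$ is supported in $\overline D$, $\dv\B\xi=\xi$, and
\begin{equation}\label{bog}
\|\B\xi\|_{W^{j+1,m}(\R^d)}\le C\|\xi\|_{W^{j,m}(\R^d)},\qquad j=-1,0,1,\quad1<m<\infty ;
\end{equation}
see \cite{CM}. If $(u,\phi)$ solves \eqref{eq} and $b=\B(u\cdot\nabla\chi)$, then $\widetilde u=\chi u-b\in H^1_0(D)$ is divergence free and
\begin{equation}\label{loc}
\lambda\widetilde u-\Delta\widetilde u+\nabla(\chi\phi)=\chi F-\lambda b+\phi\nabla\chi+E(u)\quad\text{in }\Omega .
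\end{equation}
Here $E(u)=\Delta b-2(\nabla u)\nabla\chi-u\Delta\chi$ satisfies $\|E(u)\|_{L^m}\le C\|u\|_{W^{1,m}(D)}$.

Fix $\theta$. An exponent $q$ is called \emph{admissible} if $3/2\le q\le3+\e$ in case (I), where $\e=\e(M,\theta)>0$ is small, and if $1<q<\infty$ in case (II). We use three known facts for admissible $q$.

\begin{itemize}
\item[(F1)] $P_D$ is bounded on $L^q(D)$ and $L^{q'}(D)$, uniformly in $k$ \cite{FMM}.

\item[(F2)] If $h\in H^1$ is harmonic in $\Omega\cap B(x,1/2)$ with zero Neumann data on $\partial\Omega\cap B(x,1/2)$, then
$$
\|h\|_{L^\infty(\Omega\cap B(x,1/4))}+\|\nabla h\|_{L^q(\Omega\cap B(x,1/4))}\le C\|h\|_{L^1(\Omega\cap B(x,1/2))}.
$$

\item[(F3)] If $u\in V$ and $-\Delta u+\nabla\phi=f\in L^2(\Omega)$, then for $B=B(x,t)$ with $x\in\overline\Omega$ and $t\le1$,
$$
\|\nabla u\|_{L^q(B)}+\inf_{c\in\C}\|\phi-c\|_{L^q(\Omega\cap B)}\le Ct\,\big\||f|+t^{-2}|u|\big\|_{L^q(B(x,Ct))}.
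$$
\end{itemize}

In case (II) these are classical, and (F2) holds with $q=\infty$. For (F3) in case (I), see \cite{BS} and \cite[Lemma 2.2]{Shen}; the pressure bound follows from the gradient bound by \eqref{bog}. The bound for $h$ in (F2) is the De Giorgi--Nash estimate, after flattening and reflection. The bound for $\nabla h$ in case (I) then follows from Caccioppoli's inequality, (F1), $H^1\subset L^6$, and the identity
\begin{equation}\label{neu}
\nabla(\zeta h)=Q_D\big(h\nabla\zeta+\B(\nabla h\cdot\nabla\zeta)\big)
\end{equation}
for a cut-off $\zeta$. For $q=2$ all three facts hold in Lipschitz domains of any dimension.

The next lemma is a uniform local version of Shen's theorem.

\begin{lemma}\label{local-res}
Let $q=p$ if $p$ is admissible, and $q=3+\e$ otherwise. Put $\vartheta=d/q-d/p\in[0,1)$. Suppose that $v\in V$, $\pi,h\in L^2$ and $F\in L^2_\sigma(D)$ are supported in $\overline D$, and that $\lambda v-\Delta v+\nabla\pi=F+h$ in $\Omega$, where $\lambda\in\Sigma_\theta$ and $|\lambda|$ is large. Then
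\begin{equation}\label{lr}
|\lambda|\|v\|_{L^p}\le C\|F\|_{L^p}+C|\lambda|^{\vartheta/2}\|h\|_{L^q}.
\end{equation}
\end{lemma}

\begin{proof}
In case (II) this is the classical resolvent estimate in $D$ \cite{FS}.

In case (I) we use two results on the solution $w$ of the Stokes resolvent problem in a bounded Lipschitz cylinder $\mathcal E\subset\R^3$ over a graph. Both hold for all $\lambda\in\Sigma_\theta$. For a solenoidal force $F$, \cite[Theorem 1.1]{Shen} gives $|\lambda|\|w\|_{L^p}\le C\|F\|_{L^p}$ for $3/2\le p\le\infty$. For an arbitrary force $h$ and admissible $q$, \cite[Theorem 2.1]{Shen}, which rests on \cite{Shen12}, gives
$$
|\lambda|\|w\|_{L^q}+|\lambda|^{1/2}\|\nabla w\|_{L^q}\le C\|h\|_{L^q}.
$$
Together with
\begin{equation}\label{GN}
\|w\|_{L^p}\le C\|w\|_{L^q}^{1-\vartheta}\|\nabla w\|_{L^q}^{\vartheta},
\end{equation}
they prove \eqref{lr} in $\mathcal E$, with a constant depending on $\mathcal E$.

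Our $v$ can be viewed as a solution with bounded support in the region above an $M$-Lipschitz graph. Suppose that no single constant works for all such solutions, and choose a sequence for which the required constants tend to infinity. Cut off each graph function away from the support of the solution, keeping its Lipschitz constant below $3M$. Then shrink and translate these examples so that they occupy disjoint pieces of one $3M$-Lipschitz graph over the unit disk. They are now solutions in one cylinder $\mathcal E$. Since \eqref{lr} is invariant under dilation, this is a contradiction.
\end{proof}

The boundary estimate on which both implications rest is as follows. Let $D^t=\{x\in D:\dist(x,\partial D)<t\}$.

\begin{lemma}\label{layer}
Let $q$ be admissible. There is $\mu\in(0,1)$, equal to $1-1/q$ if $q\ge2$, such that for $t>0$ and $h\in W^{1,q'}(D;\C^d)$,
$$
\|P_Dh\|_{L^{q'}(D^t)}+\|Q_Dh\|_{L^{q'}(D^t)}\le Ct^\mu\|h\|_{W^{1,q'}(D)}.
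$$
For $q=2$ this holds for star-shaped Lipschitz domains in every dimension.
\end{lemma}

\begin{proof}
By (F1) we may assume that $h$ is smooth and $t$ is small. Put $m=q'$. The trace theorem on translates of the boundary gives
\begin{equation}\label{trace}
\|w\|_{L^m(D^t)}\le Ct^{1/m}\|w\|_{W^{1,m}(D)}.
\end{equation}
Suppose $m\le2$. We have $Q_Dh=\nabla\psi$, where $\Delta\psi=\dv h$ in $D$ and $\partial\psi/\partial n=h\cdot n$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is the Newtonian potential of $1_D\dv h$. Then $\|\psi_1\|_{W^{2,m}(D)}\le C\|h\|_{W^{1,m}}$, so \eqref{trace} applies to $h$ and $\nabla\psi_1$. The function $\psi_2$ is harmonic, and its Neumann data are bounded in $L^m(\partial D)$ by the trace theorem. The $L^m$ Neumann problem in Lipschitz domains is solvable for $1<m\le2$ \cite{JK,Ver,DK}. Hence the nontangential maximal function $(\nabla\psi_2)^*$ satisfies
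$$
\int_{D^t}|\nabla\psi_2|^m\le Ct\int_{\partial D}|(\nabla\psi_2)^*|^m\le Ct\|h\|^m_{W^{1,m}(D)} .
$$

If $m>2$, choose an admissible $m_1>m$ with $W^{1,m}\subset L^{m_1}$. Then (F1) and H\"older's inequality give the estimate with $\mu=1/m-1/m_1$.
\end{proof}

\section{Estimates for the pressure}

From now on $t_0>0$ is a small constant, and we do not distinguish between a function and its restriction to $\Omega$. For a pressure $\phi$ and $t\le t_0$, define
$$
\phi_t=\frac{\varrho_t*(1_\Omega\phi)}{\varrho_t*1_\Omega}\quad\text{in }\Omega .
$$
The denominator is bounded below, and constants are reproduced. In the situation of (F3) we therefore have
\begin{equation}\label{smooth-p}
\big\||\nabla u|+|\phi-\phi_t|+t|\nabla\phi_t|\big\|_{L^q(\Omega\cap B(x,t))}\le Ct\,\big\||f|+t^{-2}|u|\big\|_{L^q(B(x,Ct))}.
\end{equation}

\begin{lemma}\label{identity}
Let $u\in V$ and $-\Delta u+\nabla\phi=f\in L^2(\Omega;\C^d)$. For $t\le t_0$ there is $G\in L^2$, vanishing outside $\Omega_{2t}$, such that
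\begin{equation}\label{id}
Pf=-\dv(\eta_t\omega)+PG .
\end{equation}
Moreover, for admissible $q$,
\begin{align}
\|G\|_{L^q(I_k)}&\le C\big\||f|+t^{-2}|u|\big\|_{L^q(2I_k\cap\Omega_{Ct})},\label{G-est}\\
\|\nabla(\eta_t\omega)\|_{L^2(I_k)}&\le C\big\||f|+t^{-2}|u|\big\|_{L^2(2I_k)}.\label{om-est}
\end{align}
For $q=2$ the same holds with $D$ in place of $\Omega$.
\end{lemma}

\begin{proof}
Write $\eta=\eta_t$ and set
$$
G=(1-\eta)(f-\nabla\phi_t)+\omega\nabla\eta-(\phi-\phi_t)\nabla\eta .
$$
Since $\dv(\eta\omega)=\eta\Delta u+\omega\nabla\eta$, the equation gives
\begin{equation}\label{id-2}
f=\nabla\big(\eta\phi+(1-\eta)\phi_t\big)-\dv(\eta\omega)+G .
\end{equation}
Summing \eqref{smooth-p} over a covering by balls of radius $t$ proves \eqref{G-est}. The interior $H^2$ estimate for the Stokes system proves \eqref{om-est}. Thus $\eta\omega$ is an antisymmetric matrix in $H^1_0(\Omega)$. Approximating it by antisymmetric test matrices, we see that $\dv(\eta\omega)\in L^2_\sigma(\Omega)$. The gradient in \eqref{id-2} is in $L^2$ because the other terms are, so it is annihilated by $P$.
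\end{proof}

We next separate $PG$ into a local part and a long-range part. The latter is small when $G$ lives in a thin layer. Put $R_1=R\sqrt d$.

\begin{lemma}\label{param}
Let $q,m$ be admissible and $t>0$. Suppose that $G\in L^2$ vanishes outside $\Omega_t$. Then
$$
PG=Z+PG',\qquad Z=\sum_kZ_k,\quad G'=\sum_kG_k',
$$
where $Z_k,G_k'$ are supported in $\overline{D_k}$, do not depend on $q$ or $m$, and satisfy
\begin{align}
\|Z_k\|_{L^q}&\le C\|G\|_{L^q(I_k)},\label{Z-est}\\
\|Z_k\|_{W^{-1,q}(\R^d)}+\|G_k'\|_{L^m}&\le Ct^\mu\|G\|_{L^q(I_k)}.\label{gain}
\end{align}
Here $\mu=\mu(q)$ is as in Lemma \ref{layer}. In particular, $G'\in L^2$ and $G'$ vanishes outside $\Omega_{t+R_1}$.
\end{lemma}

\begin{proof}
Let $G_k=1_{I_k}G$. In $D=D_k$ write $G_k=w+\nabla\psi$, where $w=P_DG_k$ and $\psi$ has mean zero. Define
$$
Z_k=\chi w-\B(w\cdot\nabla\chi),\qquad G_k'=\B(w\cdot\nabla\chi)-\psi\nabla\chi .
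$$
Then $Z_k\in L^2_\sigma(D)\subset L^2_\sigma(\Omega)$ and $G_k=Z_k+\nabla(\chi\psi)+G_k'$ in $\Omega$. Hence $PG_k=Z_k+PG_k'$. Estimate \eqref{Z-est} follows from (F1).

The field $G_k$ vanishes outside $D^t$. For a smooth field $h$, and for $\xi\in C_0^\infty(D)$ with mean zero,
$$
\int\chi w\cdot h=\int G_k\cdot P_D(\chi h),\qquad\int\psi\,\xi=-\int G_k\cdot Q_D\B\xi .
$$
Lemma \ref{layer} and duality now give
$$
\|\chi w\|_{W^{-1,q}(\R^d)}+\|\psi\|_{L^q(D)}\le Ct^\mu\|G_k\|_{L^q}.
$$
In $\Omega\cap(5I_k\setminus I_k)$ the function $\psi$ is harmonic with zero Neumann data on $\partial\Omega$, and $w=-\nabla\psi$. By (F2), $\psi$ and $w$ are bounded in $L^m$ on the support of $\nabla\chi$ by $C\|\psi\|_{L^1(D)}$. Applying \eqref{bog}, we obtain \eqref{gain}. The case $q=m=2$ justifies the summation over $k$.
\end{proof}

Let $H(p,q,\rho)$ denote the statement that $\|PG\|_{p,q}\le C\|G\|_{p,q}$ for all $G\in L^2$ vanishing outside $\Omega_\rho$.

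\begin{lemma}\label{exponent}
For admissible $q$ and $G\in L^2(\Omega;\C^d)$,
\begin{equation}\label{loc-reg}
\|PG\|_{L^q(I_k)}\le C\|G\|_{L^q(D_k)}+C\|PG\|_{L^1(D_k)} .
\end{equation}
If $q$ and $m$ are admissible, then $H(p,m,\rho+R_1)$ implies $H(p,q,\rho)$. In particular, $H(2,q,\rho)$ holds for all $\rho$.
\end{lemma}

\begin{proof}
In $D$ we have $QG-Q_DG=\nabla h$, where $h$ is harmonic in $\Omega\cap5I_k$ with zero Neumann data on $\partial\Omega$. Thus \eqref{loc-reg} follows from (F1), (F2) and Poincar\'e's inequality. By Lemma \ref{param} and \eqref{loc-reg},
$$
\|PG\|_{p,q}\le\|Z\|_{p,q}+C\|G'\|_{p,q}+C\|PG'\|_{p,m}\le C\|G\|_{p,q}.
$$
For the last assertion take $p=m=2$.
\end{proof}

\section{Sufficiency}

\begin{thm}\label{suff}
Assume {\rm(I)} or {\rm(II)}. If $H(p,m,\rho)$ holds for some admissible $m$ and some $\rho>0$, then {\rm(b)} holds.
\end{thm}

\begin{proof}
Let $q$ and $\vartheta$ be as in Lemma \ref{local-res}, and let $Y=Y(p,\kappa)$. After a further dilation we may assume $\rho\ge1+2R_1$. By Lemma \ref{exponent},
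\begin{equation}\label{HY}
\|PG\|_{Y,q}\le C\|G\|_{Y,q}\quad\text{if }G\in L^2\text{ vanishes outside }\Omega_{1+R_1}.
\end{equation}
Let $u$ solve \eqref{eq} with $F\in L^2_\sigma\cap L^p$, and suppose that $t=|\lambda|^{-1/2}$ is small. Put
$$
f=F-\lambda u=Au,\qquad U=|F|+|\lambda||u| .
$$

Step 1. The norm $\|U\|_{Y,p}$ is finite.

For $p\le2$ this follows from $u\in L^2$. For $p>2$, finitely many applications of (F3) at unit scale and of Sobolev's inequality give
$$
\|u\|_{L^p(I_k)}\le C_\lambda\big(\|F\|_{L^p(CI_k)}+\|u\|_{L^2(CI_k)}\big),
$$
and the right-hand side belongs to $\ell^p$.

\medskip
Step 2. Set $\nu=\mu+1/q-1/p\le1$ and
$$
a_k=\|f\|_{W^{-1,q}(RI_k)}+\|u\|_{W^{1,q}(RI_k)}+t\|f\|_{L^q(RI_k)} .
$$
We show that
\begin{equation}\label{a-est}
\|a\|_Y\le Ct^\nu\|U\|_{Y,p}.
\end{equation}

By (F3), the last two terms of $a_k$ are at most $Ct\|U\|_{L^q(2RI_k)}$. For the first term, Lemmas \ref{identity} and \ref{param} give
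$$
f=-\dv(\eta_t\omega)+Z+PG'\quad\text{in }\R^d .
$$
The $W^{-1,q}(RI_k)$ norm of $\dv(\eta_t\omega)$ is at most $C\|\nabla u\|_{L^q(RI_k)}$, which has just been estimated. By \eqref{gain} and \eqref{HY}, the contribution of $Z+PG'$ to $\|a\|_Y$ is at most $Ct^\mu\|G\|_{Y,q}$. Finally, $|2I_k\cap\Omega_{Ct}|\le Ct$, so \eqref{G-est} and H\"older's inequality give
$$
\|G\|_{Y,q}\le Ct^{1/q-1/p}\|U\|_{Y,p}.
$$
This proves \eqref{a-est}.

\medskip
Step 3. Localization.

Normalize $\phi$ to have mean zero on $D=D_k$. Testing $\nabla\phi=f+\Delta u$ with $\B\xi$ shows that $\|\phi\|_{L^q(D)}\le Ca_k$. In \eqref{loc}, write $\chi F-\lambda b=F_k+\beta$, where
$$
F_k=\chi F-\B(F\cdot\nabla\chi)\in L^2_\sigma(D),\qquad\beta=\B(f\cdot\nabla\chi).
$$
By \eqref{bog} and Sobolev's inequality,
$$
\|F_k\|_{L^p}\le C\|F\|_{L^p(D)},\qquad\|\beta\|_{L^q}+t\|\nabla\beta\|_{L^q}\le Ca_k .
$$
In particular $\|\beta\|_{L^p}\le Ct^{-\vartheta}a_k$, by \eqref{GN}. Apply Lemma \ref{local-res} to $\widetilde u$ with $h=\beta+\phi\nabla\chi+E(u)$, for which $\|h\|_{L^q}\le Ca_k$. Since $\lambda u=\lambda\widetilde u+F-F_k-\beta$ on $I_k$, we obtain
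$$
|\lambda|\|u\|_{L^p(I_k)}\le C\|F\|_{L^p(D_k)}+Ct^{-\vartheta}a_k .
$$
Hence, by \eqref{a-est},
$$
\|U\|_{Y,p}\le C\|F\|_{L^p}+Ct^{\nu-\vartheta}\|U\|_{Y,p}.
$$
If $q=p$, then $\nu-\vartheta=\mu>0$. Otherwise $d=3$, $q>3$, and
$$
\nu-\vartheta=1-\frac3q+\frac2p>0,
$$
even for $p=\infty$. For small $t$ the last term can therefore be absorbed. Letting $\kappa\to\infty$ gives \eqref{res}.
\end{proof}

\section{Necessity}

All fields in this section are real. The first lemma measures the viscous boundary layer in a bounded domain. Estimates of this kind go back to \cite{BS}; we include the short proof.

\begin{lemma}\label{half}
Let $h\in H^1(D;\R^d)$, $0<t\le t_0$ and $z_t=(I+t^2A_D)^{-1}P_Dh$. Then
$$
\|z_t-P_Dh\|_{L^2}+t\|\nabla z_t\|_{L^2}\le Ct^{1/2}\|h\|_{H^1(D)}.
$$
\end{lemma}

\begin{proof}
Put $f=A_Dz_t$ and $X^2=\|\nabla z_t\|_{L^2}^2+t^2\|f\|_{L^2}^2$. Since $z_t+t^2f=P_Dh$, Lemma \ref{identity}, applied in $D$, gives
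$$
X^2=\int_Dh\cdot f=\int_D\eta_t\omega:\nabla h+\int_DP_Dh\cdot G .
$$
By \eqref{G-est} and Poincar\'e's inequality in the layer, $\|G\|_{L^2}\le CX/t$. Lemma \ref{layer} with $q=2$ now yields $X^2\le Ct^{-1/2}X\|h\|_{H^1}$. The left-hand side of the desired estimate is at most $2tX$.
\end{proof}

\begin{lemma}\label{cacc}
Let $g\in L^2(\Omega;\R^d)$ and $v=(I+t^2A)^{-1}Pg$. Put $g_k=\|g\|_{L^2(2RI_k)}$ and $v_k=\|v\|_{L^2(2RI_k)}$. If $I_k$ meets $\Omega$ and $0<t\le\sigma\le t_0$, then
\begin{align}
t\|\nabla v\|_{L^2(I_k)}&\le C\big(g_k+t^{1/2}v_k\big),\label{c1}\\
\|v-\varrho_\sigma*v\|_{L^2(I_k)}&\le C\big(g_k+\sigma^{1/2}v_k\big).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Write $v-t^2\Delta v+\nabla\phi=g$, and normalize $\phi$ so that $\phi_t$ has mean zero on $D$. Applying \eqref{smooth-p} with force $t^{-2}(g-v)$ and pressure $t^{-2}\phi$, we get
$$
t\|\nabla v\|_{L^2(D)}+t^{-1}\|\phi-\phi_t\|_{L^2(D)}+\|\phi_t\|_{H^1(D)}\le C(g_k+v_k).
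$$
Let $b=\B(v\cdot\nabla\chi)$, so that $\|b\|_{H^1}\le Cv_k$, and let $\widetilde v=\chi v-b$. By \eqref{loc},
$$
\widetilde v=(I+t^2A_D)^{-1}P_D(h_1+h),
$$
where
$$
h_1=\chi g+(\phi-\phi_t)\nabla\chi+t^2E(v),\qquad h=\phi_t\nabla\chi-b .
$$
These satisfy $\|h_1\|_{L^2}\le C(g_k+tv_k)$ and $\|h\|_{H^1(D)}\le C(g_k+v_k)$. With $z_t$ as in Lemma \ref{half}, the energy inequality gives
$$
\|\widetilde v-z_t\|_{L^2}+t\|\nabla(\widetilde v-z_t)\|_{L^2}\le2\|h_1\|_{L^2}.
$$
Since $v=\widetilde v+b$ on $3I_k$, Lemma \ref{half} proves \eqref{c1}. Using that lemma for both $t$ and $\sigma$, we also find
$$
\|\widetilde v-z_\sigma\|_{L^2}+\sigma\|\nabla(z_\sigma+b)\|_{L^2}\le C(g_k+\sigma^{1/2}v_k).
$$
Now write $v=(\widetilde v-z_\sigma)+(z_\sigma+b)$ on $3I_k$. The inequality $\|w-\varrho_\sigma*w\|_{L^2}\le\sigma\|\nabla w\|_{L^2}$, applied to $w=z_\sigma+b\in H^1(\R^d)$, gives \eqref{c2}.
\end{proof}

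\begin{thm}\label{nec}
Assume {\rm(I)} or {\rm(II)}, with $p<\infty$. Suppose that \eqref{res} holds for all $F\in C^\infty_{0,\sigma}(\Omega)$ and all large positive $\lambda$. Then $H(p,2,\rho)$ holds for every $\rho>0$.
\end{thm}

\begin{proof}
Put
$$
r=p',\qquad s=\max(2,r),\qquad\gamma=\max(1/2,1/r)<1,\qquad W=e^{-\delta}.
$$
The exponent $s$ is admissible. Let $g\in L^2(\Omega;\R^d)$ with $\|g\|_{r,s}<\infty$; note that $\|g\|_{r,s}$ dominates both $\|g\|_{L^r}$ and $\|g\|_{r,2}$. For small $t$, let $v=(I+t^2A)^{-1}Pg$ and let $\omega$ be its vorticity. Take $Y=Y(r,\kappa)$ and
$$
N=\|Wv\|_{Y,2}<\infty .
$$

Step 1. Reduction to the vorticity.

The weight $W$ is comparable to a constant on each cube $2RI_k$. Hence \eqref{c2} gives
$$
N\le C\|W(\varrho_\sigma*v)\|_{Y,2}+C\|g\|_{r,s}+C\sigma^{1/2}N .
$$
Fix $\sigma$ so small that the last term can be absorbed, and assume $t\le\sigma$. Every $x\in\R^d$ lies within distance $\delta(x)+C$ of a point whose distance from $\Omega$ is at least $1$. At that point $\varrho_\sigma*v$ vanishes. Integrating along the segment, we obtain
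$$
\sup_{I_k}W|\varrho_\sigma*v|\le C\sum_le^{-|k-l|}\|\nabla(\varrho_\sigma*v)\|_{L^\infty(I_l)} .
$$
Because of the no-slip condition, $v\in H^1(\R^d)$ and $\Delta v=\dv\omega$ in $\R^d$. Thus $\nabla v=\mathcal R\omega$, where the entries of $\mathcal R$ are second-order Riesz transforms. With $\varphi_\sigma=\sigma^{-d}\varphi(\cdot/\sigma)$, it follows that
\begin{equation}\label{N-est}
N\le C\|g\|_{r,s}+C\|T\omega\|_{Y,\infty},\qquad T\omega=\varphi_\sigma*\mathcal R(\varphi_\sigma*\omega).
\end{equation}
For $1<m<\infty$, the Calder\'on--Zygmund theorem gives
\begin{equation}\label{CZ}
\|Tw\|_{m,\infty}\le C\|\varphi_\sigma*w\|_{L^m}\le C\|w\|_{m,1}.
\end{equation}
In particular $\|Tw\|_{Y,\infty}\le C\|w\|_{Y,1}$.

\medskip
Step 2. We prove that
\begin{equation}\label{v-est}
\|Wv\|_{r,2}\le Ct^{-\gamma}\|g\|_{r,s}.
\end{equation}

Let $\eta=\eta_{\alpha t}$, with $\alpha\in(0,1)$ to be chosen. Let $\xi\in C_0^\infty(\R^d)$ be an antisymmetric matrix with $\|\xi\|_{L^p}\le1$, and put $a=\varphi_\sigma*\xi$. Then $\|a\|_{p,\infty}+\|\nabla a\|_{L^p}\le C$. The field $F=\dv(\eta a)$ belongs to $C^\infty_{0,\sigma}(\Omega)$. Since $\nabla\eta$ lives in a layer of thickness $2\alpha t$,
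$$
\|F\|_{L^p}\le C(\alpha t)^{-1+1/p}=C(\alpha t)^{-1/r}.
$$
By the symmetry of the resolvent,
$$
\int\eta\omega:a=-2\int v\cdot F=-2\int g\cdot(I+t^2A)^{-1}F .
$$
The hypothesis of the theorem, with $\lambda=t^{-2}$, and duality therefore give
\begin{equation}\label{inner}
\|\varphi_\sigma*(\eta\omega)\|_{L^r}\le C(\alpha t)^{-1/r}\|g\|_{r,s}.
\end{equation}
For the rest of the vorticity, the Cauchy--Schwarz inequality and \eqref{c1} give
$$
\|(1-\eta)\omega\|_{L^1(I_k)}\le C(\alpha t)^{1/2}\|\nabla v\|_{L^2(I_k)}\le C\alpha^{1/2}\big(t^{-1/2}g_k+v_k\big).
$$
The left-hand side vanishes unless $I_k$ meets $\Omega_1$, and near such cubes $W\ge c>0$. Combining this with \eqref{N-est}, \eqref{CZ} and \eqref{inner}, we obtain
$$
N\le C_\alpha t^{-\gamma}\|g\|_{r,s}+C\alpha^{1/2}N,
$$
with $C$ independent of $\alpha$. Choose $\alpha$ small and let $\kappa\to\infty$. This proves \eqref{v-est}.

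\medskip
Step 3. Recovery of the projection.

Apply Lemma \ref{identity} to $v$, with $f=t^{-2}(g-v)$, and multiply by $t^2$. This gives
$$
Pg=v-t^2\dv(\eta_t\omega)+PG,
$$
where $G$ vanishes outside $\Omega_{2t}$. By \eqref{G-est} and Poincar\'e's inequality in the layer,
$$
\|G\|_{L^2(I_k)}\le C\big\||g|+|v|\big\|_{L^2(2I_k\cap\Omega_{Ct})}\le C\|g\|_{L^2(2I_k)}+Ct\|\nabla v\|_{L^2(3I_k)}.
$$
The first inequality shows that $\|G\|_{L^2}\le C\|g\|_{L^2}$. The second, with \eqref{c1} and \eqref{v-est}, shows that
$$
\|G\|_{r,2}\le C\|g\|_{r,s}+Ct^{1/2}\|Wv\|_{r,2}\le Ct^{1/2-\gamma}\|g\|_{r,s}.
$$
Now use Lemma \ref{param} with $q=2$, for which $\mu=1/2$. It gives $PG=Z+Pg'$, where $\|Z\|_{r,2}\le C\|G\|_{r,2}$ and
$$
\|g'\|_{r,s}\le Ct^{1-\gamma}\|g\|_{r,s},\qquad\|g'\|_{L^2}\le Ct^{1/2}\|g\|_{L^2}.
$$
Since $\gamma<1$, we can fix $t$, independently of $g$, so that both factors are at most $1/2$. For this $t$, \eqref{v-est} and \eqref{om-est} yield
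$$
\|W(Pg-Pg')\|_{r,2}=\big\|W\big(v-t^2\dv(\eta_t\omega)+Z\big)\big\|_{r,2}\le C\|g\|_{r,s}.
$$
Repeat the construction with $g'$ in place of $g$, and so on. The iterates decrease geometrically in both norms. Thus the resulting telescoping series converges to $Pg$ in $L^2$, and
\begin{equation}\label{dual}
\|WPg\|_{r,2}\le C\|g\|_{r,s}.
\end{equation}

\medskip
Step 4. Duality.

Let $G\in L^2$ now be any field vanishing outside $\Omega_\rho$. For bounded $g$ with compact support, \eqref{dual} gives
$$
\Big|\int PG\cdot g\Big|=\Big|\int G\cdot Pg\Big|\le Ce^\rho\|G\|_{p,2}\|g\|_{r,\infty}.
$$
Hence $\|PG\|_{p,1}\le Ce^\rho\|G\|_{p,2}$, and \eqref{loc-reg} with $q=2$ gives $H(p,2,\rho)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Assume (a). The Laplace transform gives the hypothesis of Theorem \ref{nec}, so (c) holds for every $\rho$. If (c) holds for some $\rho$, Theorem \ref{suff} gives (b); this step includes $p=\infty$ in case (I). If (b) holds, we obtain (a) by representing $e^{-\tau A}F$ as a Dunford integral over the boundary of a sector $\lambda_1+\Sigma_\theta$ with $\lambda_1$ large.

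When $p$ is admissible, the $L^p$ form of \eqref{cond} is $H(p,p,\rho)$. It implies (b) by Theorem \ref{suff}, and it follows from (c) by Lemma \ref{exponent}. This completes the proof. Corollary \ref{cor} follows by taking $\rho>\sup\delta$. \qed

\appendix

\section{Lipschitz graph domains}

We prove part 3 of Theorem \ref{examples}. The argument is a large-scale form of the Neumann estimates in \cite{GS,Shen}. Let $S$ be large. If $g_1\in L^2$ vanishes on $B(k,S)$, then $Qg_1$ is the gradient of a harmonic function in $\Omega\cap B(k,S)$ with zero Neumann data. The De Giorgi--Nash and Caccioppoli estimates give
$$
\|Qg_1\|_{L^2(I_k)}\le CS^{1-d/2-\alpha}\|g_1\|_{L^2}
$$
for some $\alpha>0$. By duality, for $g$ supported in $I_k$,
$$
\|Qg\|_{L^2(|x-k|>S)}\le CS^{1-d/2-\alpha}\|g\|_{L^2}.
$$
Let $\Gamma_S=\Omega_1\cap\{2S\le|x-k|<4S\}$. Apply \eqref{neu} and Lemma \ref{layer} with $q=2$, rescaled to cylinders of size $cS$. This gives
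$$
\|Qg\|_{L^2(\Gamma_S)}\le CS^{-1/2}\|Qg\|_{L^2(|x-k|>S)}.
$$
At most $CS^{d-1}$ unit cubes meet $\Gamma_S$, so $\|1_{\Gamma_S}Qg\|_{1,2}\le CS^{-\alpha}\|g\|_{L^2}$. Summing over dyadic $S$ and then over $k$, we find
$$
\|1_{\Omega_1}Pg\|_{r,2}\le C\|g\|_{r,2}
$$
for $r=1$. The case $r=2$ is trivial. Interpolation and duality give (c) for $2\le p\le\infty$. \qed

\section{Two counterexamples}

Both examples force a circulation through a narrow passage. The mechanism is related to the failure of the Helmholtz decomposition in \cite{Bog} and of the Riesz transform on connected sums \cite{CD}.

Let $\zeta\in C_0^\infty(\R^d)$, let $\beta=\beta(x_2)$ be smooth, and put $g=\beta\nabla\zeta$ on $\Omega$. For $w\in L^2_\sigma(\Omega)$ we have $\int w\cdot g=-\int\zeta\beta'w_2$. Consequently, if $z\in C^\infty_{0,\sigma}(\Omega)$ and $|\int\zeta\beta'z_2|=1$, then
\begin{equation}\label{flux}
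\|z\|_{L^2}^{-2}\le\|Pg\|_{L^2}^2\le\int_\Omega|\zeta\beta'|\,|Pg| .
\end{equation}

\begin{proof}[\bf Proof of part 1 of Theorem \ref{examples}]
Take the edges of the square lattice in $\R^2\times\{0\}\subset\R^d$. Delete the edge from $(i,0)$ to $(i,1)$ unless $i=4^n$ for some $n\ge1$. What remains consists of two half-lattices joined by sparse bridges. Let $\Omega$ be a smooth domain between the $1/10$- and $1/5$-neighborhoods of this set, formed from finitely many local patterns. It is uniformly $C^3$, and $\Omega=\Omega_1$.

Let $L=4^n$ be large, and let $y$ be the midpoint of the $n$th bridge. Choose $\zeta\in C_0^\infty(B(y,L/2))$ equal to $1$ on $B(y,L/4)$, with $|\nabla\zeta|\le C/L$. Let $\beta$ increase from $0$ to $1$ on $[1/3,2/3]$. Then
$$
\|g\|_{p,2}\le CL^{2/p-1},
$$
and $\zeta\beta'$ vanishes on $\Omega\setminus B(y,1)$.

Send a unit current up the $n$th bridge and down the preceding one. In each half-lattice it can be closed by a finitely supported flow of energy at most $C\log L$. This is the usual bound for the effective resistance of a square grid: the current is spread over about $j$ edges at distance $j$ from the nearer endpoint. Mollifying the resulting divergence-free measure at scale $1/20$ gives a field $z$ as in \eqref{flux}, with $\|z\|_{L^2}^2\le C\log L$. Hence
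$$
\|Pg\|_{p,2}\ge c/\log L .
$$
Letting $n\to\infty$ shows that (c) fails for $p>2$. Since $P$ is symmetric and $\Omega=\Omega_1$, it also fails for $p<2$. Theorem \ref{main} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of part 2 of Theorem \ref{examples}]
Step 1. Construction of the domain.

For small $\epsilon>0$, let $K(\epsilon)$ consist of the two boxes
$$
\{\epsilon\le\pm x_1\le3,\ |x_2|\le\epsilon,\ |x_i|\le3\text{ for }i\ge3\},
$$
made smooth and convex by rounding within distance $\epsilon/10$ of their edges. Consider any domain that agrees with $\R^d\setminus K(\epsilon)$ in $(-5,5)^d$. Fix $\zeta\in C_0^\infty((-2,2)^d)$ equal to $1$ on $(-1,1)^d$, and let $\beta$ increase from $0$ to $1$ on $[-\epsilon/2,\epsilon/2]$, with $\beta'\le C/\epsilon$.

Choose $\Psi\in C_0^\infty((-4,4)^2)$ equal to $1$ near the cross-section of the right box and to $0$ near that of the left box, with $|\nabla\Psi|\le C/(\epsilon+|x_1|+|x_2|)$. Choose also $\xi\in C_0^\infty((-1,1)^{d-2})$ with integral one. The field
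$$
z=\xi(x_3,\dots,x_d)\,(\partial_2\Psi,-\partial_1\Psi,0,\dots,0)
$$
can be used in \eqref{flux}, and $\|z\|_{L^2}^2\le C\log(1/\epsilon)$. In the fluid, $\zeta\beta'$ is supported in a set of measure $C\epsilon^2$. Hence
\begin{equation}\label{unb}
\|g\|_{L^p}\le C,\qquad\|Pg\|_{L^p}\ge c\,\epsilon^{2/p-1}/\log(1/\epsilon).
\end{equation}

Let $\epsilon_n\to0$. Let $K_n$ be the image of $K(\epsilon_n)$ under a fixed similarity that maps $[-5,5]^d$ into $\{1<|x|<2\}$. Choose $c_n\in(0,1)$ so that $c_n^{-1}\partial K_n$ is uniformly $C^3$, with bounds independent of $n$ and with large $r_0$. Define
$$
\Omega=\R^d\setminus\bigcup_{n\ge1}L_nK_n,\qquad L_n\ge(10/c_n)^n,\quad L_{n+1}\ge10nL_n .
$$
This domain is uniformly $C^3$. By \eqref{unb} and scaling, $P$ is unbounded on $L^p$ for $p>2$, and so also for $p<2$.

\medskip
Step 2. A growth estimate.

Write $B_T=B(0,T)$. Let $h$ be harmonic in $\Omega\cap B_S$ with zero Neumann data on $\partial\Omega$, and set $J(T)=T^{-d/2}\|\nabla h\|_{L^2(\Omega\cap B_T)}$. We claim that
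\begin{equation}\label{J}
J(T)\le CJ(T')\quad\text{if }2L_n\le T\le T'\le\min(S,L_{n+1}),
\end{equation}
where $C$ depends only on $d$. We may assume $T'\ge4T$. Let $h_0$ be harmonic in $B_{T'}$ and equal to $h$ on $\partial B_{T'}$. The annulus $B_{T'}\setminus B_T$ contains no obstacle, so
$$
\|\nabla h_0\|_{L^2(B_{T'})}\le C\|\nabla h\|_{L^2(B_{T'}\setminus B_{T'/2})}.
$$
Put $e=h-h_0$. Extend $e$ from the annulus to $\bar e\in H^1_0(B_{T'})$ with $\|\nabla\bar e\|_{L^2(B_T)}\le C\|\nabla e\|_{L^2(B_{2T}\setminus B_T)}$. Testing the equation for $h$ with $e$ and that for $h_0$ with $\bar e$, we get
$$
\int_{\Omega\cap B_{T'}}|\nabla e|^2=\int_{B_T}\nabla h_0\cdot\nabla\bar e-\int_{\Omega\cap B_T}\nabla h_0\cdot\nabla e .
$$
Thus $\|\nabla e\|_{L^2(\Omega\cap B_{T'})}\le C\|\nabla h_0\|_{L^2(B_T)}$, and \eqref{J} follows from the interior estimate for $h_0$.

Passing from $L_n$ to $2L_n$ costs only a factor $2^{d/2}$, and $L_{n+1}/L_n\to\infty$. Therefore
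$$
J(T)\le C_\alpha(S/T)^\alpha J(S)\qquad\text{for all }\alpha>0\text{ and }2L_1\le T\le S .
$$
Now let $2\le r<\infty$ and $g\in C_0^\infty(\Omega;\R^d)$. Split $g$ into its parts in $B_T$ and in the dyadic annuli outside $B_T$. The $L^2$ bound for $Q$ and the last estimate with $\alpha<d/r$ give
\begin{equation}\label{avg}
\|Qg\|_{L^2(B_T)}\le CT^{d/2-d/r}\|g\|_{L^r},\qquad T\ge2L_1 .
\end{equation}

\medskip
Step 3. Verification of (c).

Cover the part of $\Omega_1$ next to $L_nK_n$ by balls $B$ of radius $c_nL_n$, with bounded overlap. We may assume that $c_n$ is small enough for fixed dilates $CB$ of these balls to lie in $\{L_n<|x|<2L_n\}$. At the scale of $B$ the boundary is uniformly smooth. As in the proof of \eqref{loc-reg}, write $Qg=Q_Dg+\nabla h$ in a smooth domain $D$ with $\Omega\cap2B\subset D\subset\Omega\cap CB$. By (F1), (F2) and \eqref{avg},
$$
\|Q_Dg\|_{L^r(D)}\le C\|g\|_{L^r(CB)},\qquad\sup_{\Omega\cap B}|\nabla h|\le Cc_n^{-d/2}L_n^{-d/r}\|g\|_{L^r}.
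$$
The part of $\Omega_1$ under consideration has measure at most $CL_n^{d-1}$. Summing over the balls and over $n$, we obtain
$$
\|Qg\|_{L^r(\Omega_1)}^r\le C\Big(1+\sum_nc_n^{-dr/2}L_n^{-1}\Big)\|g\|_{L^r}^r .
$$
The series converges for every $r<\infty$. By duality, the $L^p$ form of \eqref{cond} holds for $p=r'\in(1,2]$. Theorem \ref{main} now gives (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} K. Abe and Y. Giga, \emph{Analyticity of the Stokes semigroup in spaces of bounded functions}, Acta Math. 211 (2013), 1--46.

\bibitem{AGH} K. Abe, Y. Giga, and M. Hieber, \emph{Stokes resolvent estimates in spaces of bounded functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 537--559.

\bibitem{vB} L. von Below, \emph{The Stokes and Navier--Stokes equations in layer domains with and without a free surface}, Ph.D. thesis, TU Darmstadt, 2014.

\bibitem{Bog} M. E. Bogovski\u{\i}, \emph{Decomposition of $L_p(\Omega;\R^n)$ into the direct sum of subspaces of solenoidal and potential vector fields}, Soviet Math. Dokl. 33 (1986), 161--165.

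\bibitem{BGMST} M. Bolkart, Y. Giga, T.-H. Miura, T. Suzuki, and Y. Tsutsui, \emph{On analyticity of the $L^p$-Stokes semigroup for some non-Helmholtz domains}, Math. Nachr. 290 (2017), 2524--2546.

\bibitem{BS} R. M. Brown and Z. Shen, \emph{Estimates for the Stokes operator in Lipschitz domains}, Indiana Univ. Math. J. 44 (1995), 1183--1206.

\bibitem{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010), 297--320.

\bibitem{CD} T. Coulhon and X. T. Duong, \emph{Riesz transforms for $1\le p\le2$}, Trans. Amer. Math. Soc. 351 (1999), 1151--1169.

\bibitem{DK} B. Dahlberg and C. Kenig, \emph{Hardy spaces and the Neumann problem in $L^p$ for Laplace's equation in Lipschitz domains}, Ann. of Math. 125 (1987), 437--465.

\bibitem{FMM} E. Fabes, O. Mendez, and M. Mitrea, \emph{Boundary layers on Sobolev--Besov spaces and Poisson's equation for the Laplacian in Lipschitz domains}, J. Funct. Anal. 159 (1998), 323--368.

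\bibitem{FKS} R. Farwig, H. Kozono, and H. Sohr, \emph{An $L^q$-approach to Stokes and Navier--Stokes equations in general domains}, Acta Math. 195 (2005), 21--53.

\bibitem{FS} R. Farwig and H. Sohr, \emph{Generalized resolvent estimates for the Stokes system in bounded and unbounded domains}, J. Math. Soc. Japan 46 (1994), 607--643.

\bibitem{GHHS} M. Geissert, H. Heck, M. Hieber, and O. Sawada, \emph{Weak Neumann implies Stokes}, J. Reine Angew. Math. 669 (2012), 75--100.

\bibitem{GS} J. Geng and Z. Shen, \emph{Resolvent estimates in $L^\infty$ for the Stokes operator in nonsmooth domains}, Invent. Math. (2026).

\bibitem{HS} M. Hieber and J. Saal, \emph{The Stokes equation in the $L^p$-setting: well-posedness and regularity properties}, Handbook of Mathematical Analysis in Mechanics of Viscous Fluids, Springer, 2018.

\bibitem{JK} D. Jerison and C. Kenig, \emph{The Neumann problem on Lipschitz domains}, Bull. Amer. Math. Soc. 4 (1981), 203--207.

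\bibitem{Shen12} Z. Shen, \emph{Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains}, Arch. Ration. Mech. Anal. 205 (2012), 395--424.

\bibitem{Shen} Z. Shen, \emph{Resolvent estimates for the Stokes operator in a three-dimensional Lipschitz domain}, arXiv:2609.02552 (2026).

\bibitem{Ver} G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984), 572--611.

\end{thebibliography}

\end{document}
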